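\documentclass[twoside,10pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ii}{\mathbf i}\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newtheorem*{theo*}{\sc Theorem}
\newtheorem*{prop*}{\sc Proposition}
\newtheorem*{lemm*}{\sc Lemma}
\newtheorem*{coro*}{\sc Corollary}
\theoremstyle{definition}\newtheorem*{defi*}{\sc Definition}
\theoremstyle{remark}\newtheorem{rema}{\sc Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Smooth mixing rank one flows]{Smooth mixing rank one flows with
singular spectra, from dimension two on}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a rank one flow whose cutting numbers are subpolynomial in the
heights of its towers is isomorphic to a $C^\infty$ volume preserving flow on
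$\TT^d$, for any $d\geq2$. As an application we obtain smooth flows, already
on the two torus, that are mixing and of rank one, and whose spectrum is simple
and carried by a group of Hausdorff dimension zero.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}\label{main}
A measure preserving flow is mixing when the spectral measures of its zero mean
observables have Fourier transforms that vanish at infinity. This is automatic
if the spectrum is absolutely continuous. It is much harder to reconcile with a
singular spectrum, especially for smooth systems. Fayad \cite{F3} showed that
the two properties coexist for some $C^\infty$ volume preserving flows and
diffeomorphisms of $\TT^d$, $d\geq3$. We prove the following stronger result.

\begin{theo*}
For every $d\geq2$ there is a $C^\infty$ flow $T^t$ on $\TT^d$ that preserves
Lebesgue measure, has exactly one fixed point, and satisfies:
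\begin{enumerate}
\item[(i)] the flow is mixing and of rank one;
\item[(ii)] its spectrum is simple, and its maximal spectral type is carried by
a $\sigma$-compact subgroup of $\RR$ of Hausdorff dimension zero. In particular
the spectral type and all its convolution powers are purely singular;
\item[(iii)] for every $t\neq0$ the diffeomorphism $T^t$ is mixing, and its
spectral type is carried by a subgroup of the circle of Hausdorff dimension
zero. Its spectrum is simple for all $t$ outside a set of Hausdorff dimension
zero.
\end{enumerate}
\end{theo*}

The range $d\geq2$ is optimal, since a volume preserving diffeomorphism of the
circle is an isometry. To our knowledge, no smooth conservative mixing flow or
diffeomorphism of a surface was known to have a singular spectrum, and no
$C^\infty$ mixing flow of rank one was known on any compact manifold. The lack
of $C^\infty$ models for mixing rank one constructions is pointed out in
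\cite{F3}. The closest result is Fayad's mixing rank one flow of class $C^1$ on
$\TT^3$ \cite{F2}.

We first give a criterion for a rank one flow to have a smooth model. We then
build an abstract flow that meets the criterion and has the required spectrum.

\subsection{Rank one flows and smooth realization.}\label{real}
A rank one flow is specified by heights $h_n>0$, cutting numbers $r_n\geq2$ and
positions $0=c_{n,0}<\dots<c_{n,r_n}=h_{n+1}$, $n\geq0$, such that the spacers
$$s_{n,i}=c_{n,i}-c_{n,i-1}-h_n,\qquad 1\leq i\leq r_n,$$
are nonnegative. The tower $X_n$, of height $h_n$, is cut into $r_n$ equal
columns, and column $i$, $0\leq i<r_n$, is placed at height $c_{n,i}$ in
$X_{n+1}$. Points move upwards at unit speed. We always assume that the total
measure $\mu$ is finite, and we normalize it. Finiteness means that
$$h_n\asymp A_n:=r_0\cdots r_{n-1},$$
where $\asymp$ says that the ratio stays between two positive constants.

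Equivalently, the flow is a special flow over the odometer on
$\Omega=\prod_n\{0,\dots,r_n-1\}$ with its uniform measure. Outside a countable
set, two sequences $\ii=(i_n)$ and $\ii'=(i'_n)$ lie on the same orbit exactly
when they differ in finitely many places, and the time from $\ii$ to $\ii'$ is
then
\begin{equation}\label{time}
\sum_n\,(c_{n,i'_n}-c_{n,i_n}).
\end{equation}
Rank one flows are ergodic. They have simple spectrum, because any finite
family of functions can be approximated from the cyclic space of a thin slice
at the bottom of a tower.

\begin{defi*}[Slow cuts]
A rank one flow has {\sl slow cuts} if it can be constructed with
$\log r_n/\log h_n\to0$.
\end{defi*}

\begin{theo*}[Criterion for smooth realization]
Let $d\geq2$. Every rank one flow with slow cuts is isomorphic to a $C^\infty$
flow on $\TT^d$ that preserves Lebesgue measure and has exactly one fixed point.
\end{theo*}

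\begin{rema}
Nothing is asked of the spacers beyond finiteness of the measure. Since
$h_n\geq2^nh_0$, the criterion covers all constructions with $r_n=e^{o(n)}$.
Among them are the unit suspensions of the dyadic odometer and of Chacon's
map, and the mixing flows of Ryzhikov and Troitskaya \cite{RT}, whose symmetric
squares have simple spectrum.
\end{rema}

\begin{rema}
Up to a homeomorphism, our models are reparametrizations of minimal linear
flows with one stopping point. The vector field is flat at that point, so it is
not analytic. A fixed point is unavoidable for a smooth conservative mixing
flow on $\TT^2$ \cite{Ka}. For $d\geq3$ the flows of \cite{F3} have none, and
our method does not retain this feature.
\end{rema}

\subsection{Spectral type of conservative flows on tori and surfaces.}
\label{appl}
Katok \cite{Ka} showed that smooth reparametrizations of minimal linear flows
on $\TT^2$ have simple singular spectrum and are not mixing. There are two
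known ways around this obstruction to mixing.

The first is to raise the dimension. Fayad obtained analytic mixing
reparametrizations on $\TT^3$ in \cite{F1}, and the examples of \cite{F2,F3}
are modifications of these. Abdedou, Fayad and Kessi \cite{AFK} found analytic
reparametrizations on $\TT^5$ with countable Lebesgue spectrum. For
diffeomorphisms, a recent preprint \cite{OAI} constructs a smooth example on
$\TT^3$ with simple Lebesgue spectrum.

The second is to allow fixed points, as in Kochergin's mixing flows on surfaces
\cite{Ko}. Fayad, Forni and Kanigowski \cite{FFK} proved that such flows on
$\TT^2$ typically have countable Lebesgue spectrum if the singularity is of a
sufficiently strong power type. Typical minimal flows with nondegenerate
saddles have singular spectrum \cite{CFKU,FKU}, but they are not mixing
\cite{U}. Theorem \ref{main} shows that a mixing flow with the phase portrait
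of \cite{FFK} can have the opposite spectral behavior.

\medskip\noindent{\sl Realization by time change.}
Ornstein and Smorodinsky \cite{OS} showed that measurable time changes can be
replaced by continuous ones. Arnoux, Ornstein and Weiss \cite{AOW} used cutting
and stacking to represent ergodic flows of finite entropy as smooth flows on
open surfaces. The issue in Theorem \ref{real} is to obtain smoothness on a
compact manifold. We insert the spacers of stage $n$ close to the stopping
point, in a region whose volume is $h_n^{-o(1)}$ and through which the flux is
only $h_n^{-1+o(1)}$. With slow cuts each derivative costs a factor
$h_n^{o(1)}$, so the vector field is flat at that point.

\medskip\noindent{\sl Rank one and mixing.}
Mixing rank one systems go back to Ornstein's random spacers \cite{Or}, which
Prikhod'ko adapted to flows \cite{Pr}. Singularity of the spectrum for these
random constructions is due to Bourgain \cite{B} for transformations and to
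el Abdalaoui \cite{Ab} for flows. We use spacers that are random but constant
on long blocks. Each block is an almost periodic set of small measure, an idea
close to the localized periodic approximations of \cite{F3}. This gives

\begin{theo*}
There is a mixing rank one flow with slow cuts whose maximal spectral type is
carried by a $\sigma$-compact subgroup of $\RR$ of Hausdorff dimension zero.
\end{theo*}

Ryzhikov \cite{Ry} proved that a mixing rank one flow is mixing of all orders
and has minimal self-joinings. We therefore have

\begin{coro*}
There is a $C^\infty$ area preserving flow on $\TT^2$ with simple singular
spectrum that is mixing of all orders and has minimal self-joinings.
\end{coro*}

Section \ref{S2} contains the proof of Theorem \ref{real}. Theorems \ref{appl}
and \ref{main} are proved in Section \ref{S3}. Statements are referred to by
the number of their subsection.

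\section{Smooth realization of flows with slow cuts}\label{S2}

We fix $d\geq2$ and put $m=d-1$.

\subsection{Reduction to special flows.}\label{smooth}
For $v\in\RR^m$, let $R$ be the translation by $v$ on $\TT^m$. The Birkhoff sums
$S_q\varphi$, $q\in\ZZ$, are defined by $S_1\varphi=\varphi$ and
$S_{q+q'}\varphi=S_q\varphi+S_{q'}\varphi\circ R^q$. We write $|x|$ for the
distance from $x$ to $0$.

\begin{defi*}
A {\sl tempered ceiling} is a smooth integrable function
$\varphi:\TT^m\setminus\{0\}\to(0,\infty)$ such that, for all $\eps>0$ and
$k\geq0$ and for suitable positive constants,
\begin{equation}\label{temp}
\varphi(x)\geq c_\eps|x|^{-m+\eps},\qquad
\|D^k\varphi(x)\|\leq C_{k,\eps}|x|^{-m-k-\eps}.
\end{equation}
\end{defi*}

\begin{prop*}
A special flow over a translation of $\TT^m$ and under a tempered ceiling is
isomorphic to a $C^\infty$ flow on $\TT^d$ that preserves Lebesgue measure and
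has exactly one fixed point.
\end{prop*}

\subsection{}\label{repr}
Theorem \ref{real} follows from Proposition \ref{smooth} and the next statement.

\begin{prop*}
Every rank one flow with slow cuts is isomorphic to a special flow over a
minimal translation of $\TT^m$ and under a tempered ceiling.
\end{prop*}

We prove Proposition \ref{repr} in \S\S\ref{cuts}--\ref{iso}, and Proposition
\ref{smooth} in \S\ref{blow}.

\subsection{Choice of the cutting numbers.}\label{cuts}
Keeping only a subsequence of the towers does not change the flow, and we use
this freedom first.

\begin{lemm*}
A flow with slow cuts can be constructed with
\begin{equation}\label{reg}
r_n\geq20d,\qquad \sum_n\frac1{r_n}<\infty,\qquad
\frac{\log r_{n+1}}{\log r_n}\to1,\qquad r_n=A_n^{o(1)}.
\end{equation}
\end{lemm*}

\begin{proof}
The function
$\gamma(t)=\sup\{\log r_k/\log A_k: k\geq1,\ \log A_{k+1}\geq t\}$ is positive
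and nonincreasing, and it tends to $0$. Let
$\eta_n^2=\max_{1\leq j\leq n}j\gamma(j)/n$. Then
$$\eta_n\to0,\qquad \eta_{n+1}/\eta_n\to1,\qquad
\eta_n^2\geq\gamma(n),\qquad \eta_n^2\geq\gamma(1)/n.$$
Hence $\tau_n=\prod_{1\leq j<n}(1+\eta_j)$ exceeds $e^{c\sqrt n}$ for some
$c>0$ and all large $n$. Let $k_n$ be the least index with
$\log A_{k_n}\geq\tau_n$. For large $n$,
$$0\leq\log A_{k_n}-\tau_n\leq\gamma(\tau_n)\tau_n\leq\eta_n^2\tau_n,$$
so that $\log(A_{k_{n+1}}/A_{k_n})\sim\eta_n\tau_n$. This quantity is
$o(\tau_n)$, it eventually exceeds $n$, and the ratio of its consecutive values
tends to $1$. It suffices to keep $X_0$ and the towers $X_{k_n}$ with $n$ large.
\end{proof}

From now on (\ref{reg}) is assumed. Note that $A_{n+j}=A_n^{1+o(1)}$ for fixed
$j$.

\subsection{Choice of the translation on $\TT^m$.}\label{trans}
Put $a_n=r_n-2$. The two columns left out will provide the time spent near the
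fixed point. For $z=(p,q)\in\RR^m\times\RR$ write $q(z)=q$. Let
$b_{-m},\dots,b_0$ be the vectors $(p,1)$, where $p$ runs through $0$ and the
standard basis of $\ZZ^m$. Define
$$b_{n+1}=a_nb_n+b_{n-m},\qquad q_n=q(b_n).$$
For $m=1$ this is the continued fraction recursion, and in general it is a
recursion of Jacobi--Perron type. For each $n\geq0$ the vectors
$b_{n-m},\dots,b_n$ form a basis of $\ZZ^d$. Let $\xi_n(z)$ be the coordinate of
$z$ on $b_n$ in this basis.

The closed cones spanned by these bases decrease, so they all contain some
vector $(v,1)$. This defines $R$. Put $w_n=\xi_n(v,1)\geq0$. Substituting
$b_{n-m}=b_{n+1}-a_nb_n$ to pass from each basis to the next, we find
\begin{equation}\label{dec}
(v,1)=w_nb_n+\sum_{j=n-m}^{n-1}w_{j+m+1}b_j,\qquad
w_n=a_nw_{n+1}+w_{n+m+1}.
\end{equation}
If one $w_n$ vanished, so would all later ones, which is impossible. Thus
$a_n\leq w_n/w_{n+1}\leq a_n+1$. Likewise $a_n\leq q_{n+1}/q_n\leq a_n+1$. By
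(\ref{reg}) and (\ref{dec}),
\begin{equation}\label{size}
h_n\asymp q_n\asymp 1/w_n\asymp A_n,\qquad q_nw_n\leq1.
\end{equation}

Let $\pi(p,q)=qv-p$ and $e_n=\pi b_n\in\RR^m$. For $z\in\ZZ^d$ we have
$R^{q(z)}x=x+\pi z$ modulo $\ZZ^m$. Applying $\pi$ to (\ref{dec}) gives
\begin{equation}\label{rel}
e_n=-\sum_{j=n-m}^{n-1}\frac{w_{j+m+1}}{w_n}\,e_j.
\end{equation}
Define a linear map of $\RR^m$ by
$E_n(t_{n-m},\dots,t_{n-1})=-\sum_jt_je_j$.

\begin{lemm*}
The translation $R$ is minimal, $|\det E_n|=w_n$, and
$$\|E_n\|\leq A_n^{-1/m+o(1)},\qquad \|E_n^{-1}\|\leq A_n^{1/m+o(1)}.$$
\end{lemm*}

\begin{proof}
We have $b_j=q_j(v,1)-(e_j,0)$. Hence
$|\det E_n|=|\det(b_{n-m},\dots,b_{n-1},(v,1))|=w_n$.

Let $M_n=\max_{n-m\leq j<n}|e_j|$. By (\ref{rel}), $|e_n|\leq mM_n/a_n$. So
$M_n$ is nonincreasing, and (\ref{reg}) gives
$$\frac{M_{n+m}}{M_n}\leq\max_{0\leq j<m}\frac m{a_{n+j}}
=\Big(\frac{A_{n+m}}{A_n}\Big)^{-1/m+o(1)}.$$
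Multiplying these inequalities yields $M_n\leq A_n^{-1/m+o(1)}$. Cramer's rule
then gives $\|E_n^{-1}\|\leq CM_n^{m-1}/w_n\leq A_n^{1/m+o(1)}$.

Finally, suppose that $k\in\ZZ^m$ and $k\cdot v\in\ZZ$. The integers
$k\cdot e_n$ tend to $0$, so they eventually vanish. Then $k\cdot\pi z=0$ on a
basis of $\ZZ^d$, and $k=0$.
\end{proof}

\subsection{Towers for the translation.}\label{tow}
Put $\delta_j=1/a_{j+m}$ and
$$P_n=E_n\Big(\prod_{j=n-m}^{n-1}[\delta_j,\,1-(n-j)\delta_j]\Big)
\subset\RR^m.$$
Let $I_0=\{3d\}$, and $I_n=\{3d,\dots,a_n-3d\}$ for $n\geq1$.

\begin{lemm*}
If $i\in I_n$, then $P_{n+1}+ie_n\subset P_n$.
\end{lemm*}

\begin{proof}
Let $E_{n+1}t\in P_{n+1}$. By (\ref{rel}), $E_{n+1}t+ie_n=E_nt'$, where
$$t'_{n-m}=(i-t_n)\frac{w_{n+1}}{w_n},\qquad
t'_j=t_j+(i-t_n)\frac{w_{j+m+1}}{w_n}\quad(n-m<j<n).$$
The first number lies between $(3d-1)/(a_n+1)$ and $1-3d/a_n$, hence in
$[\delta_{n-m},1-m\delta_{n-m}]$. For the others, $j+m\geq n+1$, and
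$$0\leq t'_j-t_j\leq\frac{a_nw_{j+m+1}}{w_n}
\leq\frac{w_{j+m+1}}{w_{j+m}}\leq\delta_j.\qedhere$$
\end{proof}

\subsection{Bump functions with exact Birkhoff sums.}\label{bump}
Fix a smooth nondecreasing function $\vartheta$ that equals $0$ on
$(-\infty,-1]$, $1/2$ at $-1/2$, and $1$ on $[1,\infty)$. Put
$$\beta_j(t)=\vartheta\Big(\frac t{\delta_j}\Big)
-\vartheta\Big(\frac{t-1}{\delta_j}\Big),\qquad
B_n(E_nt)=\prod_{j=n-m}^{n-1}\beta_j(t_j).$$
The function $\beta_j\geq0$ is supported in $[-\delta_j,1+\delta_j]$. It equals
$1$ on $[\delta_j,1-\delta_j]$ and is at least $1/2$ on
$[-\delta_j/2,\delta_j/2]$. Its integer translates add up to $1$. Therefore
$B_n=1$ on $P_n$, $\int B_n=w_n$, and
\begin{equation}\label{unity}
\sum_{z\in\ZZ^d,\ \xi_n(z)=l}B_n(x+\pi z)=1\qquad(x\in\RR^m,\ l\in\ZZ).
\end{equation}
Let $\bar B_n$ be the $\ZZ^m$-periodization of $B_n$, and put
$N_n=q_n-mq_{n-1}$. The next lemma is a smooth version of the classical fact
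that parallelepipeds spanned by vectors of $\ZZ v+\ZZ^m$ are bounded remainder
sets, for which see \cite{GL}.

\begin{lemm*}
Let $n\geq1$, $y,y'\in P_n$, and let $u$ be an integer with $|u|<N_n$.
\begin{enumerate}
\item[(a)] $S_u\bar B_n(y)=\one_{u>0}$.
\item[(b)] If $R^uy=y'$ in $\TT^m$, then $u=0$ and $y=y'$ in $\RR^m$.
\item[(c)] If $y'=y+\pi z$ with $z\in\ZZ^d$, then
$S_{q(z)}\bar B_n(y)=\xi_n(z)$.
\end{enumerate}
\end{lemm*}

\begin{proof}
Call $z\in\ZZ^d$ {\sl active} if $B_n(y+\pi z)\neq0$. In that case
$\pi z=E_nt$ with all $|t_j|\leq1$. The vector $z+\sum t_jb_j$ lies in the
kernel of $\pi$, so it equals $(q(z)+\sum t_jq_j)(v,1)$. Applying $\xi_n$, we get
\begin{equation}\label{order}
|q(z)-\xi_n(z)/w_n|\leq mq_{n-1}.
\end{equation}
Since $B_n(y)=1$, (\ref{unity}) shows that $0$ is the only active vector with
$\xi_n=0$. Since $1/w_n\geq q_n$, every other active vector has
$|q(z)|\geq N_n$. This proves (a) and (b).

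For (c), $z$ is likewise the only active vector with its value of $\xi_n$.
Exchanging $y$ and $y'$ if necessary, assume $\xi_n(z)\geq0$. We have
$1/w_n>2mq_{n-1}$, so (\ref{order}) shows that of two active vectors with
different $\xi_n$, the one with larger $\xi_n$ has larger $q$. Hence an active
vector $z'$ satisfies $0\leq q(z')<q(z)$ exactly when
$0\leq\xi_n(z')<\xi_n(z)$. By (\ref{unity}), each of these values of $\xi_n$
contributes $1$ to the Birkhoff sum.
\end{proof}

\subsection{Choice of the ceiling function.}\label{ceil}
Set $h_j=h_0$ for $j<0$. Let $\alpha_{n,i}=s_{n,i}$ for $1\leq i<a_n$, and
define $\alpha_{n,0}$ by
\begin{equation}\label{alpha}
\alpha_n:=\sum_{i=0}^{a_n-1}\alpha_{n,i}=h_{n+1}-a_nh_n-h_{n-m}.
\end{equation}
Since $h_{n+1}=r_nh_n+\sum_is_{n,i}$, we have
$\alpha_{n,0}\geq2h_n-h_{n-m}\geq h_n$. Define
$$\varphi=h_0+\sum_{n\geq0}\varphi_n,\qquad
\varphi_n(x)=\sum_{i=0}^{a_n-1}\alpha_{n,i}\,\bar B_{n+1}(x-ie_n).$$

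\begin{lemm*}
The function $\varphi$ is a tempered ceiling.
\end{lemm*}

\begin{proof}
We have $\int\varphi_n=\alpha_nw_{n+1}\leq C(1-a_nh_n/h_{n+1})$. This is
summable, because $\prod_na_nh_n/h_{n+1}>0$ by (\ref{reg}) and (\ref{size}).

By Lemma \ref{trans} and (\ref{reg}), $\varphi_n$ is supported in
$\{|x|\leq A_n^{-1/m+o(1)}\}$, and for each $k$
$$\|\varphi_n\|_{C^k}\leq A_n^{1+k/m+o(1)}.$$
So the series is locally finite away from $0$, and the terms that contribute at
$x$ have $A_n\leq C_\eps|x|^{-m-\eps}$. As $A_n$ grows at least geometrically,
the upper bounds in (\ref{temp}) follow.

The term $i=0$ shows that $\varphi_n\geq2^{-m}h_n$ on a ball around $0$ of radius
$\rho_n=A_n^{-1/m+o(1)}$. Given a small $x\neq0$, take the largest $n$ with
$|x|\leq\rho_n$. Then $|x|>\rho_{n+1}=A_n^{-1/m+o(1)}$, and so
$\varphi(x)\geq2^{-m}h_n\geq|x|^{-m+o(1)}$.
\end{proof}

\subsection{Proof of Proposition \ref{repr}.}\label{iso}
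We identify a cross-section of the rank one flow with a cross-section of the
special flow over $R$ under $\varphi$, in a way that respects times.

\medskip\noindent{\sl The cross-sections.}
By (\ref{reg}), the set $\Omega'=\prod_nI_n$ has positive measure in $\Omega$.
For $\ii\in\Omega'$ put
$$y_n(\ii)=\sum_{k\geq n}i_ke_k,\qquad t_n(\ii)=\sum_{k<n}i_kq_k,\qquad
\iota(\ii)=y_0(\ii)\bmod\ZZ^m.$$
The sets $P_n$ shrink to $0$, so Lemma \ref{tow} shows that the series converges
and that $y_n(\ii)\in P_n$. Moreover $\iota(\ii)=R^{t_n(\ii)}y_n(\ii)$. By
induction, $t_n<q_n$ and $t_{n+1}<(a_n-3d+1)q_n$, whence
\begin{equation}\label{tn}
0<t_n(\ii)<N_n-q_{n-1}\qquad(n\geq1).
\end{equation}
The word $(i_0,\dots,i_{n-1})$ is recovered from $t_n$ by successive Euclidean
divisions. By Lemma \ref{bump}(b), the sets $R^{t_n}P_n$ attached to different
words are thus disjoint embedded copies of $P_n$ in $\TT^m$.

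It follows that $\iota$ is a homeomorphism onto a compact set $\mathcal K$, the
decreasing intersection over $n$ of the unions of these copies. The number of
words is $\asymp A_n$ and the volume of $P_n$ is $\asymp1/A_n$, so $\mathcal K$
has positive Lebesgue measure. The images of two cylinders of the same length
are translates of each other. Hence $\iota$ carries the uniform measure of
$\Omega'$ to the normalized Lebesgue measure of $\mathcal K$.

\medskip\noindent{\sl Orbits.}
If $\ii,\ii'\in\Omega'$ differ in finitely many places, then
$\iota(\ii')=R^t\iota(\ii)$ with $t=\sum(i'_k-i_k)q_k$. Conversely, suppose
$\iota(\ii')=R^t\iota(\ii)$ and take $n$ with $q_{n-1}\geq|t|$. By (\ref{tn}),
$|t+t_n(\ii)-t_n(\ii')|<N_n$. Lemma \ref{bump}(b) gives $y_n(\ii)=y_n(\ii')$.
Since $\iota$ is injective, $i_k=i'_k$ for all $k\geq n$.

\medskip\noindent{\sl Times.}
We claim that $S_t\varphi(\iota(\ii))$ then equals (\ref{time}). Both
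expressions are additive and each $I_n$ is an interval of integers. So we may
assume that $\ii'$ is obtained from $\ii$ by adding $1$ to a single digit $i_n$.
Then $t=q_n$, and $n\geq1$ since $I_0$ is a singleton.

Let $x=\iota(\ii)$, and fix $k\geq0$ and $0\leq i<a_k$. We have
$x-ie_k=R^uy$, where
$$y=y_{k+1}(\ii),\qquad u=t_{k+1}(\ii)-iq_k=(i_k-i)q_k+t_k(\ii).$$
Define $y'$ and $u'$ from $\ii'$ in the same way. By (\ref{tn}) and
$i_k\geq3d$, both $|u|$ and $|u'|$ are less than $N_{k+1}$. For $k\geq1$ we have
$0<t_k<q_k$, so $u>0$ exactly when $i\leq i_k$, and $u'>0$ exactly when
$i\leq i'_k$. We now apply Lemma \ref{bump} to
$$S_{q_n}\bar B_{k+1}(x-ie_k)
=S_{q_n+u}\bar B_{k+1}(y)-S_u\bar B_{k+1}(y).$$
\begin{itemize}
\item If $k\geq n$, then $y'=y$ and $u'=u+q_n$. By (a), the value is
$\one_{i\leq i'_k}-\one_{i\leq i_k}$. This is $1$ if $k=n$ and $i=i_n+1$, and
$0$ otherwise.
\item If $k<n$, then $y'=y+e_n$ and $u'=u$. The value is
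$$S_{q_n}\bar B_{k+1}(y)+S_u\bar B_{k+1}(y')-S_u\bar B_{k+1}(y),$$
which equals $\xi_{k+1}(b_n)$ by (a) and (c).
\end{itemize}
Summing with the weights $\alpha_{k,i}$, we obtain
$$S_{q_n}\varphi(x)=\ell_n(b_n)+s_{n,i_n+1},\qquad
\ell_n(z):=h_0\,q(z)+\sum_{k<n}\alpha_k\,\xi_{k+1}(z).$$

Let us check that $\ell_n(b_j)=h_j$ for $n-m\leq j\leq n$. This is clear for
$n=0$. The form $\ell_{n+1}=\ell_n+\alpha_n\xi_{n+1}$ agrees with $\ell_n$ on
$b_{n+1-m},\dots,b_n$, and by (\ref{alpha})
$$\ell_{n+1}(b_{n+1})=a_nh_n+h_{n-m}+\alpha_n=h_{n+1}.$$
Thus $S_{q_n}\varphi(x)=h_n+s_{n,i_n+1}=c_{n,i_n+1}-c_{n,i_n}$, as claimed.

\medskip\noindent{\sl Conclusion.}
The odometer and $R$ are ergodic. So the two flows are isomorphic to the special
flows over their first return maps to $\Omega'$ and $\mathcal K$, under the
corresponding return times. The map $\iota$ preserves normalized measures,
orbits and times. It therefore conjugates the first return maps and matches the
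return times. Together with Lemmas \ref{trans} and \ref{ceil}, this proves
Proposition \ref{repr}. \qed

\subsection{Proof of Proposition \ref{smooth}.}\label{blow}
Let $\varphi$ be any tempered ceiling. Parametrize $\TT^d$ by
$z=(x,s)\mapsto(x+sv,s)$, with $x\in\TT^m$ and $-1/2\leq s<1/2$. In these
coordinates the linear flow of direction $(v,1)$ is generated by $\partial_s$,
and Lebesgue measure is $dz=dx\,ds$. Suppose that $g$ is smooth and positive on
$\TT^d\setminus\{0\}$ and that
\begin{equation}\label{fiber}
\int_{-1/2}^{1/2}g(x,s)\,ds=\varphi(x)\qquad(x\neq0).
\end{equation}
Then the flow of $g^{-1}\partial_s$, with the measure $g\,dz$, is isomorphic to
the special flow. We shall choose $g$, and then find a change of coordinates,
singular at $0$, in which both the measure and the vector field are smooth.

\medskip\noindent{\sl Step 1: the density.}
Let $0\leq\chi\leq1$ be smooth, equal to $1$ near $z=0$ and supported in
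$\{|z|<1/4\}$. Put
$$g_0(z)=\chi(z)\sum_{k\geq2}\gamma_k|z|^{-d+1/k},\qquad
\bar g_0(x)=\int g_0(x,s)\,ds.$$
We have $\int_\RR|z|^{-d+1/k}ds\leq C|x|^{-m+1/k}$. By the lower bound in
(\ref{temp}), we can therefore choose $0<\gamma_k<2^{-k}$ so that
$\bar g_0\leq\varphi/4$. Differentiating under the integral gives
$\|D^j\bar g_0(x)\|\leq C_j|x|^{-m-j}$. With $c=\frac14\inf\varphi>0$, the
function $\tilde\varphi=\varphi-c-\bar g_0$ is positive and obeys the upper
bounds in (\ref{temp}).

Take a smooth probability density $\kappa$ supported in $(1,2)$, and a smooth
function $\ell:\TT^m\setminus\{0\}\to(0,1/8]$ equal to $|x|$ near $0$. Then
$$g(x,s)=c+g_0(x,s)+\frac{\tilde\varphi(x)}{\ell(x)}\,
\kappa\Big(\frac s{\ell(x)}\Big)$$
satisfies (\ref{fiber}). It is smooth away from $z=0$, since its last term
vanishes near each point $(0,s)$ with $s\neq0$.

Near $0$ write $z=e^{-\tau}\theta$, with $\theta\in S^{d-1}$. For large $\tau$,
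$$g\,dz=\big(\omega(\tau)+p(\tau,\theta)\big)\,d\tau\,d\theta,\qquad
\omega(\tau)=ce^{-d\tau}+\sum_{k\geq2}\gamma_ke^{-\tau/k}.$$
Here $p\geq0$ is integrable and is supported in the cone $|x|\leq s\leq2|x|$,
where $|x|\asymp|z|$.

Call a function of $(\tau,\theta)$ {\sl moderate} if it and each of its
derivatives are $O(e^{\eps\tau})$ as $\tau\to\infty$, for every $\eps>0$. The
functions $\omega$ and $1/\omega$ are moderate, and so is $p$, by (\ref{temp}).
We shall use two consequences of the chain rule. A derivative of a composition
is a polynomial in the derivatives of the factors. A derivative of an inverse or
implicit function is a polynomial in the derivatives of the data and in the
reciprocal of the relevant Jacobian.

\medskip\noindent{\sl Step 2: rearrangement on spheres.}
We move the mass $p$ one coordinate at a time, as in \cite{Kn,Mo}. On the
hemisphere $s>0$ use the chart $y=x/s\in\RR^m$, in which $d\theta=J(y)\,dy$. Let
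$0\leq\zeta(\tau)\leq1$ be smooth, equal to $0$ for $\tau\leq\tau_0$ and to $1$
for $\tau\geq\tau_0+1$, where $\tau_0$ is large. The density of our measure in
the coordinates $(\tau,y)$ is $W+p_0$, with
$$p_0=\zeta pJ,\qquad W=(\omega+(1-\zeta)p)J.$$
Fix a smooth probability density $\kappa_0$ supported in $(-1,1)$ and put
$$p_j(\tau,y)=\kappa_0(y_1)\cdots\kappa_0(y_j)\int p_0\,dy_1\cdots dy_j
\qquad(1\leq j\leq m).$$
All the $p_j$ are nonnegative, moderate, and supported in $y\in[-1,1]^m$.
Moreover $p_{j-1}$ and $p_j$ have the same integral on every line parallel to the
$y_j$ axis.

On the cube $[-2,2]^m$, let $\Psi_j$ replace $y_j$ by the number $y'_j$ such that
$$\int_{-2}^{y'_j}(W+p_j)\,dy_j=\int_{-2}^{y_j}(W+p_{j-1})\,dy_j,$$
all other coordinates being fixed. This map is the identity when
$y\notin[-1,1]^m$ or $\tau\leq\tau_0$. It thus extends to a diffeomorphism of
$\TT^d\setminus\{0\}$, which preserves $\tau$ and sends $W+p_{j-1}$ to $W+p_j$.
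On the cube $W+p_j\geq\omega\min J$, so $y'_j$ is moderate.

After applying $\Psi_m\circ\dots\circ\Psi_1$, the measure has the form
$$\big(\omega(\tau)+M(\tau)k(\theta)\big)\,d\tau\,d\theta$$
for large $\tau$. Here $k\geq0$ is smooth on the sphere, and
$M=\int p\,d\theta$ is moderate and integrable.

\medskip\noindent{\sl Step 3: rearrangement on rays.}
Define $\rho(\tau,\theta)>0$ by
$$\frac{\rho^d}d=\int_\tau^\infty\omega+k(\theta)\int_\tau^\infty M.$$
The right side is moderate, and it is at least $\gamma_je^{-\tau/j}$ for every
$j\geq2$. Hence $\rho$ is moderate. The map
$\Psi_{\rm rad}(\tau,\theta)=\rho(\tau,\theta)\,\theta$ sends the measure of
Step 2 to Lebesgue measure. Since $\rho$ has nonzero derivative along each ray
and tends to $0$ uniformly, a radial interpolation extends $\Psi_{\rm rad}$ from
a small punctured ball to a diffeomorphism of $\TT^d\setminus\{0\}$.

Let $\Psi=\Psi_{\rm rad}\circ\Psi_m\circ\dots\circ\Psi_1$ and $\Psi(0)=0$. This is
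a homeomorphism of $\TT^d$ and a diffeomorphism away from $0$. The measure
$\Psi_*(g\,dz)$ equals Lebesgue measure near $0$, so it has a smooth positive
density on all of $\TT^d$.

\medskip\noindent{\sl Step 4: smoothness at the fixed point.}
As a map from $(\tau,\theta)$ to $\RR^d$, $\Psi$ is moderate, and the absolute
value of its Jacobian is $\omega+p\geq\omega$. Consequently all derivatives of
$\tau$ and $\theta$ with respect to the new variable $\Psi(z)$ are
$O(e^{\eps\tau})$. Every derivative of $\Phi:=\Psi^{-1}=e^{-\tau}\theta$ is then
$O(e^{-\tau/2})$, and so tends to $0$ at the origin. Hence $\Phi$ is $C^\infty$
and flat at $0$.

Near $0$ we have $(g\circ\Phi)\det D\Phi=1$. Therefore
$$\Psi_*(g^{-1}\partial_s)=(\det D\Phi)\,(D\Phi)^{-1}\partial_s.$$
The components of this vector field are, up to sign, minors of $D\Phi$ of order
$d-1\geq1$. It thus extends to a $C^\infty$ vector field on $\TT^d$ that is flat
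at $0$, has no other zero, and preserves $\Psi_*(g\,dz)$.

By Moser's theorem \cite{Mo}, two smooth positive densities of the same total
mass on a closed connected manifold differ by a diffeomorphism. A last smooth
conjugacy therefore turns the normalized invariant measure into Lebesgue
measure. This proves Proposition \ref{smooth}, and with it Theorem \ref{real}.
\qed

\section{Application: mixing with a spectrum of dimension zero}\label{S3}

We write $\ee(t)=e^{2\pi\sqrt{-1}\,t}$, and $\|t\|$ for the distance from $t$ to
$\ZZ$. The spectral measure $\sigma_F$ of a function $F$ is defined by
$\langle F\circ T^t,F\rangle=\int\ee(\lambda t)\,d\sigma_F(\lambda)$.

For a rank one flow, call $F$ a {\sl tower function} if it is bounded, has zero
mean, vanishes outside some tower $X_{n_0}$, and depends only on the height in
$X_{n_0}$. The same then holds in every later tower. Tower functions are dense
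in the space $L^2_0$ of functions with zero mean.

\subsection{Mixing criterion.}\label{mix}
Consider positions of the form
\begin{equation}\label{pos}
c_{n,i}=i(h_n+\Delta_n)+\psi_n(i),\qquad
0\leq\psi_n(i)\leq\Delta_n,\qquad \psi_n(0)=\psi_n(r_n)=0.
\end{equation}
The spacers are nonnegative, and the measure is finite if
$\sum\Delta_n/h_n<\infty$. For $1\leq k<r_n$ put
$$\Theta_{n,k}(\lambda)=\frac1{r_n}\sum_{0\leq i<r_n-k}
\ee\big(\lambda(\psi_n(i+k)-\psi_n(i))\big).$$
The next criterion is a version, for flows, of the usual reduction of mixing to
ergodic averages along sums of spacers \cite{Or,CS}.

\begin{prop*}
Assume that $r_n\to\infty$, that $\sum\Delta_n/h_n<\infty$, and that
$\max_k|\Theta_{n,k}(\lambda)|\to0$ for every $\lambda\neq0$. Then the flow is
mixing.
\end{prop*}

\begin{proof}
It suffices to show that $C(t)=\langle F\circ T^t,F\rangle$ tends to $0$ for every
tower function $F$ with $|F|\leq1$. For large $n$, let $F_n$ be $F$ viewed as a
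function of the height in $X_n$, extended by zero outside $[0,h_n)$. Put
$$C_n(t)=\frac{\mu(X_n)}{h_n}\int F_n(s+t)\overline{F_n(s)}\,ds.$$
Only the points that leave $X_n$ within time $t$ contribute to $C-C_n$, so
\begin{equation}\label{CC}
|C(t)-C_n(t)|\leq|t|/h_n.
\end{equation}
Since $F_{n+1}=\sum_iF_n(\cdot-c_{n,i})$, we have
$$C_{n+1}=\sum_{|k|<r_n}\Gamma_{n,k},\qquad
\Gamma_{n,k}(t)=\frac1{r_n}\sum_{0\leq i,\,i+k<r_n}
C_n(t-c_{n,i+k}+c_{n,i}).$$
The term $\Gamma_{n,0}=C_n$ vanishes for $|t|\geq h_n$. In general
$\Gamma_{n,k}(t)$ vanishes unless $|t-k(h_n+\Delta_n)|<h_n+\Delta_n$. For
$h_n\leq t<h_{n+1}$ it follows that
$$C_{n+2}(t)=\Gamma_{n+1,1}(t)+\sum_{k\geq1}\Gamma_{n,k}(t),$$
with at most two nonzero terms in the sum. Also
$|C(t)-C_{n+2}(t)|\leq1/r_{n+1}$ by (\ref{CC}). We are left to prove that
$\Gamma_{n,k}(t)\to0$ as $n\to\infty$, uniformly in $k\geq1$ and in $t$.

Let $\nu$ be the sum of the masses $1/r_n$ placed at the points
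$\psi_n(i+k)-\psi_n(i)$, $0\leq i<r_n-k$. It is supported in
$[-\Delta_n,\Delta_n]$. With $t'=t-k(h_n+\Delta_n)$,
$$\Gamma_{n,k}(t)=\frac{\mu(X_n)}{h_n}
\int(F_n*\nu)(s+t')\,\overline{F_n(s)}\,ds.$$
The Cauchy--Schwarz inequality and (\ref{CC}) give
$$|\Gamma_{n,k}(t)|^2\leq\iint C_n(u'-u)\,d\nu(u)\,d\nu(u')
\leq\int\max_k|\Theta_{n,k}|^2\,d\sigma_F+\frac{2\Delta_n}{h_n}.$$
By ergodicity $\sigma_F(\{0\})=0$. The right side thus tends to $0$ by dominated
convergence.
\end{proof}

\subsection{Choice of the spacers.}\label{spac}
Take $h_0=1$ and
$$K_n=n^3+2,\qquad L_n=2^n,\qquad r_n=K_nL_n,\qquad \Delta_n=nL_n.$$
We divide the columns of stage $n$ into $K_n$ blocks of length $L_n$. Given
numbers $u_{n,j}\in[0,n]$, we use (\ref{pos}) with
$$\psi_n(jL_n+l)=l\,u_{n,j}\qquad(0\leq j<K_n,\ 0\leq l<L_n).$$
We have $h_{n+1}\geq2^nh_n$, so $h_n\geq2^{n(n-1)/2}$. Hence
$\sum\Delta_n/h_n<\infty$, and the flow has slow cuts.

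\begin{lemm*}
The $u_{n,j}$ can be chosen so that, for an absolute constant $C$ and all large
$n$,
$$|\Theta_{n,k}(\lambda)|\leq C/\sqrt n\qquad
\text{whenever }1\leq k<r_n\text{ and }1/\sqrt n\leq|\lambda|\leq n.$$
\end{lemm*}

\begin{proof}
Fix $n$, and take the $u_{n,j}$ independent and uniform in $[0,n]$. Let
$i=jL_n+l$ with $l\geq1$. The difference $\psi_n(i+k)-\psi_n(i)$ is a nonzero
integer multiple of $u_{n,j}$ plus a variable independent of $u_{n,j}$. The
corresponding exponential therefore has an expectation of modulus at most
$1/(n|\lambda|)$. The indices with $l=0$ form a proportion $1/L_n$ of all
indices. Hence $|\mathbb E\,\Theta_{n,k}(\lambda)|\leq2/\sqrt n$ in the stated
range.

McDiarmid's inequality \cite{McD} concerns a real function of $K$ independent
variables that changes by at most $a$ when one variable is changed. It bounds the
probability of a deviation $\eps$ from the mean by $2\exp(-2\eps^2/(Ka^2))$.
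Changing one $u_{n,j}$ affects at most $2L_n$ terms of $\Theta_{n,k}$, so we can
take $a=4/K_n$. Treating the real and imaginary parts separately, we get
$$\mathbb P\big(|\Theta_{n,k}(\lambda)|>4/\sqrt n\big)\leq4e^{-n^2/8}.$$
Apply this to every $k$, and to every $\lambda$ in a grid of mesh
$1/(n\Delta_n)$ in the stated range. There are only $e^{O(n)}$ such pairs, so for
large $n$ some choice avoids all the bad events. Since $\Theta_{n,k}$ is
$2\pi\Delta_n$-Lipschitz, the bound extends from the grid to the whole range.
\end{proof}

We fix such a choice. By Proposition \ref{mix}, the resulting flow is mixing.

\subsection{Localization of the spectrum.}\label{loc}
Within block $j$, consecutive columns are a constant time
$g_{n,j}=h_n+\Delta_n+u_{n,j}$ apart. Let $Q_n=\lfloor L_n/K_n^3\rfloor$. For $n$
large enough that $Q_n\geq2$, put
$$Z_{n,j}=\{\lambda\in\RR:\|\lambda g_{n,j}\|\leq1/Q_n\},\qquad
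Z_n=\bigcup_{0\leq j<K_n}Z_{n,j}.$$

\begin{prop*}
If $F$ is a tower function with $|F|\leq1$, then
$\sigma_F(\RR\setminus Z_n)\leq4/K_n^2$ for all large $n$.
\end{prop*}

\begin{proof}
We drop the index $n$ from $K,L,Q$ and $g_{n,j}$. Write $F=\sum_jF^{(j)}$, where
$F^{(j)}$ is the restriction of $F$ to the columns of $X_n$ in block $j$. For
$l\leq L$, let $G_l$ be the restriction of $F$ to the first $l$ columns of that
block. Then $\|G_l\|_2^2\leq l/(KL)$ and
$G_l=\sum_{0\leq l'<l}G_1\circ T^{-l'g_j}$. Since $F^{(j)}=G_L$, we obtain
$$F^{(j)}\circ T^{-lg_j}-F^{(j)}=G_l\circ T^{-Lg_j}-G_l,$$
and therefore
$$\int|1-\ee(l\lambda g_j)|^2\,d\sigma_{F^{(j)}}(\lambda)\leq\frac{4l}{KL}.$$
Average this over $0\leq l<Q$. Outside $Z_{n,j}$, the average of the integrand is
at least $2-1/(Q\|\lambda g_j\|)\geq1$. Hence
$$\sigma_{F^{(j)}}(\RR\setminus Z_{n,j})\leq\frac{4Q}{KL}\leq\frac4{K^4}.$$
The triangle inequality, applied to the spectral projection on
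$\RR\setminus Z_n$, now gives
$\sigma_F(\RR\setminus Z_n)^{1/2}\leq K\cdot2/K^2$.
\end{proof}

\subsection{Proof of Theorem \ref{appl}.}
For large $N$, consider the compact sets
$$Y_N=[-N,N]\cap\bigcap_{n\geq N}Z_n.$$
They are symmetric, contain $0$, and increase with $N$. By Proposition \ref{loc}
and the Borel--Cantelli lemma, $\bigcup_NY_N$ carries the spectral measure of
every tower function. By density it carries the maximal spectral type.

We show that $Y_N$ has upper box dimension zero. For large $n$, the set
$Z_{n,j}$ consists of intervals of length at most $\epsilon_n=2/(Q_nh_n)$, whose
centers are at least $1/(2h_n)$ apart. Moreover
$h_{n+1}\epsilon_n\leq4r_n/Q_n\leq8K_n^4$. An interval of length $\epsilon_n$
therefore meets at most
$$K_{n+1}(16K_n^4+3)=O(n^{15})$$
of the intervals that make up $Z_{n+1}$. By induction, $Y_N$ is covered by
$e^{O(n\log n)}$ intervals of length $\epsilon_n$. On the other hand,
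$\log(1/\epsilon_{n-1})\geq n^2/4$ for large $n$. So for
$\epsilon_n\leq\epsilon<\epsilon_{n-1}$, the set $Y_N$ is covered by
$\epsilon^{-o(1)}$ intervals of length $\epsilon$.

The same property passes to every finite sum $Y_N+\dots+Y_N$. The union of all
these sums is a $\sigma$-compact subgroup $G$ of $\RR$ of Hausdorff dimension
zero, and it carries the spectrum. We saw in \S\ref{spac} that the flow is mixing
and has slow cuts. \qed

\subsection{Proof of Theorem \ref{main}.}
Apply Theorem \ref{real} to the flow of Theorem \ref{appl}. The smooth flow
obtained is mixing and of rank one, so it has simple spectrum. The group $G$
carries its maximal spectral type $\sigma$, and hence all the convolution powers
of $\sigma$. This proves (i) and (ii).

For $t\neq0$ the map $T^t$ is mixing. Its unitary operator is equivalent to
multiplication by $\ee(\lambda t)$ on $L^2(\RR,\sigma)$. Its spectral type is thus
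carried by the group $\ee(tG)$, which has Hausdorff dimension zero. If
$1/t\notin\bigcup_{k\geq1}k^{-1}G$, then $\lambda\mapsto\ee(\lambda t)$ is
injective on $G$, and the spectrum of $T^t$ is simple. The remaining values of
$t$ form a set of Hausdorff dimension zero. This proves (iii). \qed

\end{document}
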